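\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\bs}{\backslash}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Orth}{\operatorname{O}}
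\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Rational equivalence of CM cycles]{Rational equivalence of CM cycles and poles of $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjectures of Beilinson and Bloch predict that the CM cycles studied by Bruinier and Yang are rationally trivial on irreducible non-compact Shimura varieties of dimension greater than one. We prove this for the Hilbert modular surface of every real quadratic field. We also prove it, at arbitrary level, for every orthogonal Shimura variety over $\Q$ of dimension at least four. It follows that these cycles are complete intersections on affine charts, and that Hirzebruch--Zagier divisors satisfy an analogue of the Beauville--Voisin theorem.
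\end{abstract}

\maketitle

\section{Introduction}

Consider a smooth projective variety with trivial Albanese variety. If it carries a non-zero holomorphic form of positive degree, then by theorems of Mumford and Roitman its group of zero-cycles over $\C$ is infinite dimensional \cite{Mum}. Over $\bar\Q$, the conjectures of Beilinson and Bloch predict the opposite: any two points should be rationally equivalent up to torsion \cite{Be}. To our knowledge this has not been verified for a single surface with $p_g>0$.

On a Shimura variety the first zero-cycles to test are the Galois orbits of CM points. In dimension one these are Heegner divisors, and the theorem of Gross and Zagier \cite{GZ} decides when they are torsion in the Jacobian. Bruinier and Yang \cite{BY} extended this circle of ideas to orthogonal Shimura varieties of any dimension. They conjectured that Faltings heights of CM cycles are central derivatives of Rankin $L$-functions, which was proved under mild hypotheses in \cite{AGHM}. In higher dimension, however, those heights are taken against divisors that are not homologically trivial. They do not determine the class of a CM cycle in the Chow group. The purpose of this paper is to determine that class.

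\medskip

We use the setting of \cite{BY}. Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$, put $H=\GSpin(V)$, and write $\D$ for the space of oriented negative planes in $V(\R)$. A compact open subgroup $K\subset H(\A_f)$ gives the $n$-dimensional Shimura variety
\[
X_K=H(\Q)\bs \D\times H(\A_f)/K .
\]
A rational negative plane $U\subset V$ defines two points $z_U^\pm\in\D$ and a torus $H_U=\GSpin(U)$. For $h\in H(\A_f)$, the \emph{CM cycle} $Z(U,h)$ is the direct image of
\[
H_U(\Q)\bs \{z_U^\pm\}\times H_U(\A_f)/(H_U(\A_f)\cap hKh^{-1})
\longrightarrow X_K,\qquad (z,t)\mapsto (z,th).
\]
By Shimura reciprocity it is a multiple of one orbit of $\Gal(\bar\Q/\Q)$. Its points are called \emph{small CM points}. These are dense in $X_K(\C)$.

Our first result concerns the case $n=2$. Let $F$ be a real quadratic field and $X=\SL_2(\OO_F)\bs\H^2$. Let $\bar X$ be the compactification obtained by resolving the cusps. All boundary points of $\bar X$ have the same class $o\in \CH_0(\bar X)_\Q$, see Section~\ref{sect:two}.

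\begin{theorem}\label{thm:hilbert}
For every real quadratic field $F$ and every CM cycle $Z(U,h)$ on $X$,
\[
Z(U,h)=\deg Z(U,h)\cdot o\qquad\text{in }\CH_0(\bar X)_\Q .
\]
\end{theorem}

All but finitely many of these surfaces are of general type with $p_g>0$, see \cite{vdG}. Beauville and Voisin \cite{BV} showed that on a K3 surface all products of two divisors lie on one line in the Chow group. Their proof uses rational curves, which are scarce on a surface of general type. Nevertheless we obtain the following.

\begin{corollary}\label{cor:bv}
Let $D$ and $D'$ be linear combinations of Hirzebruch--Zagier divisors and boundary curves on $\bar X$. Then $D\cdot D'\in\Q\, o$.
\end{corollary}

In higher dimension we need no condition on the level. Note that $X_K$ is non-compact for $n\geq 3$, so that the conjecture predicts the vanishing of all zero-cycles on $X_K$ that are defined over $\bar\Q$.

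\begin{theorem}\label{thm:high}
Let $n\geq 4$, and let $V$ and $K$ be arbitrary. Then $Z(U,h)=0$ in $\CH_0(X_K)_\Q$ for all $U$ and $h$. More generally, the same holds for every zero-cycle which is supported on small CM points and defined over an abelian extension of $\Q$.
\end{theorem}

On the $j$-line a CM cycle is cut out by its class polynomial. The two theorems show that such equations also exist in several variables.

\begin{corollary}\label{cor:ci}
In the situation of Theorem~\ref{thm:hilbert} or Theorem~\ref{thm:high}, let $W$ be a smooth affine open subset of the complex Shimura variety that contains $Z(U,h)$. Then the ideal of all regular functions on $W$ vanishing at the points of $Z(U,h)$ is generated by $n$ elements.
\end{corollary}

Here is the idea of the proof. By work of Borcherds \cite{Bo}, W.~Zhang \cite{Zh}, and Bruinier and Raum \cite{BR}, the CM cycles are Fourier coefficients of Siegel modular forms of genus $n$ and weight $1+n/2$. We show that these are cusp forms. Suppose that they are not all zero, and let $\pi$ be an irreducible constituent of the representation they generate. At each finite place $\pi$ is a theta lift from $V$. At the real place it is a theta lift from the \emph{positive definite} space of dimension $n+2$. These local spaces form an incoherent collection in the sense of Kudla \cite{Ku2}. For $n=1$, incoherence makes a central value vanish and so brings in the derivative in the Gross--Zagier formula. For even $n\geq 2$ we show that it forbids a pole of the standard $L$-function of $\pi$ at $s=n/2$. On the other hand, Arthur's classification forces such a pole when $n=4$. For $n=2$ it leaves one alternative, which requires an everywhere unramified cusp form of very small weight. No such form exists.

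The relation between poles of standard $L$-functions and theta series is due to B\"ocherer, Weissauer, and Kudla and Rallis \cite{KR}. Combining Arthur's classification with the non-existence of small forms of conductor one is a method of Chenevier, Lannes and Ta\"ibi \cite{CL}, \cite{CT}. Among earlier results on rational equivalence, Prasanna and Srinivas used Heegner points to construct relations between zero-cycles on particular products of elliptic curves, see \cite{Lo}. Du \cite{Du} recently established modularity in the Chow group for Heegner cycles on Kuga--Sato varieties. A survey of modularity theorems is given in \cite{GT}. Such theorems place the coefficients of a generating series in a finite dimensional space. Here we show that this space is zero.

Our results fall well short of the full conjecture. They concern Galois orbits rather than individual points, and they say nothing about CM points attached to larger tori. We also do not treat $n=3$, or Hilbert modular surfaces with level structure (see Remark~\ref{rem:level}).

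Section~\ref{sect:cycles} recalls the generating series of special cycles. In Section~\ref{sect:curves} we derive two properties of this series from the geometry of special curves. Section~\ref{sect:poles} turns them into restrictions on an Arthur parameter. The case $n\geq4$ is completed in Section~\ref{sect:four}, and the case $n=2$ in Section~\ref{sect:two}.

\section{Special cycles and Siegel modular forms}
\label{sect:cycles}

From now on varieties are taken over $\C$, and Chow groups have complex coefficients. This does not affect whether a cycle is torsion. We write $\omega\in \CH^1(X_K)$ for the class of the Hodge bundle, and $V_p=V\otimes\Q_p$.

Let $V'\subset V$ be a subspace of signature $(d,2)$, let $H_{V'}=\GSpin(V')$, and let $h\in H(\A_f)$. Right translation by $h$ defines a finite morphism to $X_K$ from the Shimura variety of $V'$ of level $H_{V'}(\A_f)\cap hKh^{-1}$. The direct image of the fundamental cycle is the special cycle $Z(V',h)$. For $d=0$ it is a CM cycle, and for $d=1$ we call it a \emph{special curve}.

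We recall the weighted cycles of \cite{Ku1}. First let $K$ be neat. Let $T\in\Sym_r(\Q)$ be positive semidefinite, and let $\varphi\in S(V(\A_f)^r)^K$ be a $K$-invariant Schwartz function. For $x\in V^r$ put $Q(x)=\frac12((x_i,x_j))$. If $T$ is positive definite and $T=Q(x)$, then
\begin{equation}\label{eq:weighted}
Z(T,\varphi)=\sum_{h\in H_{x^\perp}(\A_f)\bs H(\A_f)/K}\varphi(h^{-1}x)\,Z(x^\perp,h)\in\CH^r(X_K).
\end{equation}
If there is no such $x$, the class is zero. If $T$ has rank $r-j$, then $Z(T,\varphi)\in\CH^r(X_K)$ is $(-\omega)^j$ times the analogous sum of special cycles of codimension $r-j$.

These classes are compatible with pullback to smaller levels and with the action of $H(\A_f)$. For general $K$ we choose a neat normal open subgroup $K'\subset K$ and identify $\CH^r(X_K)$ with $\CH^r(X_{K'})^K$. In this way $Z(T,\varphi)\in \CH^r(X_K)$ is defined for every $K$.

\begin{lemma}\label{lem:isolate}
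Every CM cycle $Z(U,h)$ is a positive multiple of a class $Z(T,\varphi)$ with $T\in\Sym_n(\Q)$ positive definite and $\varphi\in S(V(\A_f)^n)^K$.
\end{lemma}

\begin{proof}
Let $x$ be a basis of $U^\perp$ and $T=Q(x)$. The orbit $Kh^{-1}x$ is compact and open in the closed set $\{Q=T\}\subset V(\A_f)^n$. Hence it is the intersection of this set with a $K$-stable compact open subset of $V(\A_f)^n$. Take $\varphi$ to be the characteristic function of that subset.
\end{proof}

For a linear form $\lambda$ on $\CH^n(X_K)$ and $\tau$ in the Siegel upper half space of genus $n$, put
\[
\Theta_\lambda(\varphi)(\tau)=\sum_{T\geq0}\lambda\big(Z(T,\varphi)\big)\,e^{2\pi i\operatorname{tr}(T\tau)} .
\]
The following theorem was conjectured by Kudla. Its adelic formulation is as in \cite{YZZ}.

\begin{theorem}[\cite{Bo}, \cite{Zh}, \cite{BR}]\label{thm:mod}
The series $\Theta_\lambda(\varphi)$ is a holomorphic Siegel modular form of genus $n$ and weight $1+n/2$. The map $\varphi\mapsto\Theta_\lambda(\varphi)$ intertwines the Weil representation of $\Sp_{2n}(\A_f)$ on $S(V(\A_f)^n)^K$ with the action on modular forms by right translation. For odd $n$ the group is replaced by its metaplectic cover.
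\end{theorem}

We denote the image of this map by $\calA_\lambda$. By Lemma~\ref{lem:isolate}, all CM cycles vanish in $\CH^n(X_K)$ if $\calA_\lambda=0$ for every $\lambda$.

\section{Special curves}
\label{sect:curves}

In this section and the next, $V$ is isotropic and $n\geq2$ is even.

\subsection{The Hodge class}

Let $F$ be a real quadratic field, $\Gamma\subset\SL_2(F)$ a neat congruence subgroup, and $X_\Gamma=\Gamma\bs\H^2$. Let $\omega_1$ and $\omega_2$ be the classes of the line bundles of weights $(1,0)$ and $(0,1)$, so that $\omega=\omega_1+\omega_2$. By a \emph{modular curve} on $X_\Gamma$ we mean the image of a translate of the diagonal by an element of $\GL_2^+(F)$.

A smooth compactification of $X_\Gamma$ has irregularity zero. Therefore $\Pic(X_\Gamma)_\C$ embeds into the interior cohomology, which is the orthogonal sum
\begin{equation}\label{eq:interior}
(\C\omega_1\oplus\C\omega_2)\oplus H^2_{\mathrm{cusp}}(X_\Gamma,\C),
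\end{equation}
see \cite{vdG}. We need the theorem of Harder, Langlands and Rapoport on Tate classes over abelian fields, in the following form.

\begin{theorem}[\cite{HLR}, see also {\cite[Chapter XI]{vdG}}]\label{thm:hlr}
The class in $\Pic(X_\Gamma)_\C$ of a divisor defined over $\Q^{\mathrm{ab}}$ is a linear combination of $\omega_1$, $\omega_2$, and classes of modular curves.
\end{theorem}

\begin{proposition}\label{prop:hodge}
If $Y$ is an irreducible component of a special curve on $X_K$, then $\omega\cdot Y=0$ in $\CH^n(X_K)$.
\end{proposition}

\begin{proof}
We may shrink $K$. Let $V'$ be the ternary space belonging to $Y$. If $V'$ is isotropic, then $Y$ is the finite image of an open modular curve. There the discriminant function trivializes a power of the Hodge bundle, and the claim follows.

Suppose that $V'$ is anisotropic. Adjoining an isotropic vector of $V$ gives an isotropic subspace $V''\supset V'$ of signature $(2,2)$. It is not split, because it contains an anisotropic ternary space. So the components of its Shimura variety are Hilbert modular surfaces $X_\Gamma$. By the projection formula it suffices to treat a component $Y$ of a Shimura curve on such a surface.

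Let $M\subset\Pic(X_\Gamma)_\C$ be the span of the modular curves. As before, $\omega\cdot M=0$. We show that $[Y]\in M$. There is a linear combination $e$ of Hecke correspondences which acts on \eqref{eq:interior} as the projection to the first summand. It preserves $M$. If $C$ is a modular curve or $C=Y$, then $\omega_1$ and $\omega_2$ have the same positive degree on $C$. Since the intersection numbers $\omega_i^2$ vanish, $e[C]$ is a non-zero multiple of $\omega$. In particular $\omega\in M$.

The components of a Shimura curve are defined over $\Q^{\mathrm{ab}}$. Theorem~\ref{thm:hlr} thus gives $[Y]\in a_1\omega_1+a_2\omega_2+M$. Applying $e$ shows that $a_1=a_2$, and hence $[Y]\in M$.
\end{proof}

\begin{corollary}\label{cor:cusp}
The space $\calA_\lambda$ consists of cusp forms.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:hodge}, the coefficients of $\Theta_\lambda(\varphi)$ of rank $n-1$ vanish. Its image under the Siegel operator is therefore a singular form of genus $n-1$. A non-zero singular form of this genus has weight less than $(n-1)/2$, see \cite{Fr}. So the image is zero. Since $\calA_\lambda$ is stable under $\Sp_{2n}(\A_f)$, the same is true at every boundary component.
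\end{proof}

\subsection{The support of the Fourier expansion}

\begin{proposition}\label{prop:support}
Let $\pi_f\subset\calA_\lambda$ be a non-zero subrepresentation. The determinants of the matrices $T$ occurring in the Fourier expansions of elements of $\pi_f$ do not all lie in one class of $\Q^\times/\Q^{\times2}$.
\end{proposition}

\begin{proof}
Suppose that they do. After extending $\lambda$ to a smaller level, we may assume that $K$ is neat. Choose $\Theta_\lambda(\varphi)\in\pi_f$ with a non-zero coefficient at some positive definite $T$. Using the action of $\SL_n(\Q)$, we arrange that $T=\diag(t,T')$ with $T'$ of size $n-1$. Decomposing $\varphi$ under the action of $\hat\Z^\times$ on the first variable, we also arrange that $\varphi$ is an eigenvector for this action. Both groups act through $\Sp_{2n}(\A_f)$, so the form remains in $\pi_f$. Put
\[
c(m)=\lambda\big(Z(\diag(m,T'),\varphi)\big),\qquad g=\sum_{m>0}c(m)q^m .
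\]
Then $c(t)\neq0$, and $c(m)=0$ unless $m\in t\,\Q^{\times2}$.

Fix $y\in V^{n-1}$ with $Q(y)=T'$, and let $V'=y^\perp$. Grouping the terms of \eqref{eq:weighted} by double cosets $H_{V'}(\A_f)h_jK$ gives a finite sum
\[
Z(\diag(m,T'),\varphi)=\sum_j\iota_{j*}Z(m,\varphi_j),\qquad
\varphi_j(x)=\varphi(h_j^{-1}x,h_j^{-1}y).
\]
Here $\iota_j:X_j'\to X_K$ is the morphism defining $Z(V',h_j)$, and $\varphi_j\in S(V'(\A_f))$. By Proposition~\ref{prop:hodge}, the form $\lambda_j=\lambda\circ\iota_{j*}$ kills the Hodge class of each component of $X'_j$. Apply Theorem~\ref{thm:mod} to the curves $X_j'$. It shows that $g$ is a cusp form of weight $3/2$. After rescaling the variable, $g$ is a form with character for a group $\Gamma_0(N)$.

By a theorem of Vign\'eras \cite{Vi}, see also \cite{Br}, such a form supported on one square class is a linear combination of series $\sum_\nu\epsilon(\nu)\,\nu\, q^{a\nu^2}$ with $\epsilon$ periodic. Consequently there is an integer $N'$ such that
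\begin{equation}\label{eq:growth}
c(tp^2)=p\,c(t)\qquad\text{for all primes }p\equiv1\pmod{N'}.
\end{equation}

If $N'$ is sufficiently divisible, then for the same primes the usual Hecke relation for Heegner divisors reads
\[
Z(tp^2,\varphi_j)=(T_p\pm1)\,Z(t,\varphi_j).
\]
The quotient of $\CH^1(X'_j)$ by the Hodge classes of the components is a quotient of $J_j(\C)\otimes_\Z\C$, where $J_j$ is the Jacobian of the compactified curve. The good Hecke operators act on $J_j$ through a finite dimensional commutative semisimple algebra. The eigenvalues of $T_p$ have absolute value at most $2\sqrt p$. Hence $c(tp^2)=O(\sqrt p)$, contradicting \eqref{eq:growth}.
\end{proof}

\section{Theta lifts and poles of $L$-functions}
\label{sect:poles}

For a quadratic space $V'$ of even dimension $m$, let $\chi_{V'}$ be the quadratic character attached to $(-1)^{m/2}\det V'$. We put $\chi=\chi_V$.

Assume throughout this section that $\calA_\lambda\neq0$. By Corollary~\ref{cor:cusp} this representation is semisimple. Fix an irreducible summand $\pi_f$. It generates an irreducible cuspidal automorphic representation $\pi=\otimes_v\pi_v$ of $\Sp_{2n}(\A)$ with two properties.
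\begin{enumerate}
\item[(a)] For every prime $p$, the representation $\pi_p$ is a quotient of the Weil representation $S(V_p^n)$. If $K=\prod K_p$, it is a quotient of $S(V_p^n)^{K_p}$.
\item[(b)] The representation $\pi_\infty$ is the irreducible lowest weight module of scalar weight $1+n/2$. It is therefore the theta lift of the trivial representation of the compact group $\Orth(n+2)$, see \cite{KV}.
\end{enumerate}
We write $L^S(s,\pi\times\eta)$ for the standard $L$-function of degree $2n+1$ twisted by a quadratic character $\eta$. Here and below $S$ is a sufficiently large finite set of places, whose Euler factors are omitted.

\subsection{Incoherence}

We use two results on the theta correspondence.

\begin{theorem}[{\cite[Theorem 7.2.5]{KR}}]\label{thm:kr}
Suppose that $L^S(s,\pi\times\eta)$ has a pole at an integer $s_0\geq1$. Then $s_0\leq 1+n/2$. Moreover, there is a rational quadratic space $V'$ of dimension $2n+2-2s_0$ and character $\eta$ such that the global theta lift of $\pi$ to $\Orth(V')$ is non-zero. In particular, every $\pi_v$ is a quotient of the Weil representation attached to $V'_v$.
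\end{theorem}

\begin{theorem}[{\cite[\S1 and \S7]{SZ}}]\label{thm:sz}
Let $V_1$ and $V_2$ be even dimensional quadratic spaces over $\Q_p$ or $\R$ with the same character, lying in different Witt towers. If an irreducible representation of $\Sp_{2n}$ is a quotient of both Weil representations, then $\dim V_1+\dim V_2\geq 4n+4$.
\end{theorem}

\begin{proposition}\label{prop:nopole}
\begin{enumerate}
\item[(i)] For every quadratic character $\eta$, the function $L^S(s,\pi\times\eta)$ is holomorphic at all integers $s>n/2$.
\item[(ii)] The function $L^S(s,\pi\times\chi)$ is holomorphic at $s=n/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
If (i) fails, Theorem~\ref{thm:kr} provides a space $V'$ of dimension $n$. Suppose that the $T$-th Fourier coefficient is non-zero on $\pi_f$. Then for every $p$ there is a non-zero functional on $\pi_p$ on which the unipotent radical of the Siegel parabolic acts by the character attached to $T$. It pulls back to a distribution on $(V'_p)^n$ supported on $\{Q=T\}$. So $V'_p$ represents $T$ for all $p$. Since $T$ is non-singular of size $\dim V'$, this determines $\det T$ up to rational squares. That contradicts Proposition~\ref{prop:support}.

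If (ii) fails, we obtain a space $V'$ of dimension $n+2$ and character $\chi$. We have $2(n+2)<4n+4$. Hence Theorem~\ref{thm:sz} and property (a) give $V'_p\cong V_p$ for all $p$. In the same way, property (b) shows that $V'$ is positive definite. But the real spaces of signatures $(n,2)$ and $(n+2,0)$ have opposite Hasse invariants. This violates the product formula.
\end{proof}

\subsection{The Arthur parameter}

By Arthur's classification \cite[Theorem 1.5.2]{Ar}, the representation $\pi$ has a parameter
\[
\psi=\boxplus_i\,\tau_i[a_i],\qquad \sum_i a_id_i=2n+1 .
\]
Each $\tau_i$ is a unitary self-dual cuspidal representation of $\GL_{d_i}(\A)$. It is of orthogonal type if $a_i$ is odd, and of symplectic type if $a_i$ is even. For $p\notin S$ the Satake parameter of $\pi_p$ lies in $\SO_{2n+1}(\C)$. Its eigenvalues are the numbers $\alpha p^{j}$, where $\alpha$ is a Satake eigenvalue of some $\tau_i$ and $j\in\{\frac{1-a_i}2,\frac{3-a_i}2,\dots,\frac{a_i-1}2\}$. Thus
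\begin{equation}\label{eq:factor}
L^S(s,\pi\times\eta)=\prod_i\prod_jL^S(s-j,\tau_i\otimes\eta).
\end{equation}

We recall some facts due to Jacquet and Shalika \cite{JS1}, \cite{JS2}. The eigenvalues satisfy $p^{-1/2}<|\alpha|<p^{1/2}$. The function $L^S(s,\tau_i\otimes\eta)$ has no zero in $\Re(s)\geq1$. Finally, the cuspidal summands of an isobaric representation are determined by almost all of its Satake parameters.

\begin{proposition}\label{prop:param}
Assume that $\chi\neq1$. Let $\Pi$ be the isobaric sum of those $\tau_i$ for which $a_i=n-1$.
\begin{enumerate}
\item[(i)] For almost all $p$, the number $\chi(p)$ is a Satake eigenvalue of $\Pi$.
\item[(ii)] We have $a_i\leq n-1$ for all $i$.
\item[(iii)] The character $\chi$ is not a summand of $\Pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that all $a_i$ are at most $n$. If $a_i\geq n+1$, then $d_i=1$. So $\tau_i$ is a quadratic character $\eta$ and $a_i$ is odd. All other $a_k$ are at most $n$. At $s=(a_i+1)/2$, one factor of \eqref{eq:factor} has a pole, and the others are evaluated to the right of $1$. This contradicts Proposition~\ref{prop:nopole}(i).

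Now use property (a) and the unramified theta correspondence \cite{Ra}. For almost all $p$, the Satake parameter of $\pi_p$ has the eigenvalues $\chi(p)p^{j}$ for all integers $j$ with $|j|\leq n/2-1$. Write $\chi(p)p^{n/2-1}=\alpha p^j$ with $\alpha$ an eigenvalue of $\tau_i$. The bound on $|\alpha|$ forces $j=n/2-1$. Hence $a_i$ is odd and at least $n-1$, so $a_i=n-1$. This proves (i).

Suppose that some $a_k$ equals $n$. Then $d_k$ is even. As $\Pi\neq0$, counting dimensions gives $n=2$ and $\psi=\tau_k[2]\boxplus\Pi$ with $\Pi$ a character. By (i) this character is $\chi$. But it must be trivial, because $\psi$ has trivial determinant. This proves (ii).

By (ii), no factor of \eqref{eq:factor} vanishes at $s=n/2$. If $\chi$ were a summand of $\Pi$, one factor would have a pole there for $\eta=\chi$. So (iii) follows from Proposition~\ref{prop:nopole}(ii).
\end{proof}

\section{The case $n\geq4$}
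\label{sect:four}

\begin{theorem}\label{thm:four}
If $n=4$, then $\calA_\lambda=0$ for all $K$ and $\lambda$.
\end{theorem}

\begin{proof}
The space $V$ is isotropic, being indefinite of dimension $6$. Since $\det V>0$, the character $\chi$ belongs to an imaginary quadratic field. Suppose that $\calA_\lambda\neq0$, and let $\Pi$ be as in Proposition~\ref{prop:param}. Its dimension $d$ satisfies $1\leq d$ and $3d\leq 9$. We show that $\chi$ is a summand of $\Pi$, contradicting part (iii) of that proposition.

If $d=1$, this is clear from part (i). If $d=2$, let $\epsilon$ be the central character of $\Pi$. Then $\Pi$ and $\chi\boxplus\chi\epsilon$ have the same Satake parameters almost everywhere, so they are isomorphic.

If $d=3$, then $\psi=\Pi[3]$, and the self-dual representation $\Pi$ has trivial central character. Its Satake parameters therefore have the shape $\{1,\beta,\beta^{-1}\}$. For almost all $p$ with $\chi(p)=-1$, part (i) gives $\beta=-1$. It follows that
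\[
\Pi\boxplus1\cong(\Pi\otimes\chi)\boxplus\chi ,
\]
since both sides have the same Satake parameters almost everywhere. As $\chi\neq1$, it is a summand of $\Pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Choose a subspace $V'\supset U$ of signature $(4,2)$. Then $Z(U,h)$ is the direct image of a CM cycle under the finite morphism defining $Z(V',h)$. That cycle vanishes by Theorem~\ref{thm:four} and Lemma~\ref{lem:isolate}.

For the second assertion, let $E/\Q$ be a finite abelian extension and let $z\in X_K$ be a small CM point. Choose $K'\subset K$ so small that the field of definition $E'$ of the components of $X_{K'}$ contains $E$. Lift $z$ to $z'\in X_{K'}$. The CM cycle through $z'$ vanishes, and hence so does its restriction to the component containing $z'$. This restriction is a positive multiple of the orbit of $z'$ under $\Gal(\bar\Q/E')$. Pushing forward, we see that the orbit of $z$ under $\Gal(\bar\Q/E')$ vanishes. Any cycle over $E$ supported on small CM points is a linear combination of such orbits.
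\end{proof}

\section{The case $n=2$}
\label{sect:two}

Let $F$ be a real quadratic field of discriminant $\Delta$, with conjugation $\nu\mapsto\nu'$. As in \cite[\S8]{BY}, but without requiring $\Delta$ to be prime, we take
\[
V=\left\{\begin{pmatrix}a&\nu\\ \nu'&b\end{pmatrix};\ a,b\in\Q,\ \nu\in F\right\},\qquad Q=\det .
\]
The group $H=\{g\in\GL_2(F);\ \det g\in\Q^\times\}$ acts by $A\mapsto(\det g)^{-1}gA\,{}^tg'$. For $K=H(\A_f)\cap\GL_2(\hat\OO_F)$ we have $X_K=X$. The space $V$ is isotropic, and $\chi$ is the character of $F/\Q$. We write $F_p=F\otimes\Q_p$, and $\OO_p$ for its maximal order.

\subsection{Local parameters}

We recall what we need about the theta correspondence for $\Sp_4(\Q_p)\times\Orth(V_p)$. Let $\pi_p$ be an irreducible quotient of $S(V_p^2)$. The maximal $\pi_p$-isotypic quotient has the form $\pi_p\otimes\Sigma_p$. The representation $\Sigma_p$ has finite length and a unique irreducible quotient $\sigma_p$ \cite{GTa}. By \cite[Appendix C]{GI}, the $L$-parameters satisfy
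\begin{equation}\label{eq:prasad}
\phi(\pi_p)\otimes\chi\cong\phi(\sigma_p)\oplus1,
\end{equation}
and $\Sigma_p=\sigma_p$ if $\pi_p$ is tempered. We also use that the restriction of an $L$-parameter to the inertia group $I_p$ depends only on the cuspidal support \cite{Mo}.

\begin{lemma}\label{lem:local}
Let $\pi_p$ be an irreducible quotient of $S(V_p^2)^{K_p}$.
\begin{enumerate}
\item[(i)] The restriction of $\phi(\pi_p)\otimes\chi$ to $I_p$ is $1^{\oplus4}\oplus\chi$.
\item[(ii)] If $\pi_p$ is tempered, then the monodromy operator of $\phi(\pi_p)$ has no Jordan block of size $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
By assumption $\Sigma_p^{K_p}\neq0$. A subquotient with a $K_p$-fixed vector has Iwahori-fixed vectors. So it is a constituent of a principal series induced from a character $(\mu_1,\mu_2)$ of the torus $\Q_p^\times\times F_p^1$, trivial on the image of the diagonal matrices in $K_p$. The formula for the action shows that this image is
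\[
\Z_p^\times\times\{d'/d;\ d\in\OO_p^\times\}.
\]
Thus $\mu_1$ is unramified, and so is the character $\tilde\mu_2(d)=\mu_2(d'/d)$ of $F_p^\times$. The parameter of the principal series is $\mu_1\oplus\mu_1^{-1}\oplus\Ind\tilde\mu_2$. Its restriction to $I_p$ is $1^{\oplus3}\oplus\chi$. Since $\Sigma_p$ is indecomposable, $\sigma_p$ has the same cuspidal support as this subquotient. Now (i) follows from \eqref{eq:prasad}.

In the situation of (ii), the representation $\sigma_p=\Sigma_p$ itself has a $K_p$-fixed vector. A block of size $3$ would make $\phi(\sigma_p)$ the sum of two irreducible orthogonal representations of dimensions $3$ and $1$. Then $\sigma_p$ would be square integrable. But a square integrable representation of $\SL_2(F_p)$ has no non-zero vector fixed by $\SL_2(\OO_p)$.
\end{proof}

\subsection{Vanishing of the generating series}

\begin{theorem}\label{thm:two}
For the above $V$ and $K$ we have $\calA_\lambda=0$ for every $\lambda$.
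\end{theorem}

\begin{proof}
Suppose not, and take $\pi$ as in Section~\ref{sect:poles}. By Proposition~\ref{prop:param}, its parameter is an isobaric sum $\Pi=\boxplus\,\tau_i$ of dimension $5$ which does not contain $\chi$. By the local part of Arthur's theorem, the parameters of $\Pi_p$ and $\pi_p$ agree on $I_p$, and they coincide if $\Pi_p$ is tempered. The infinitesimal character of $\Pi_\infty$ is that of $\pi_\infty$, namely $\{1,0,0,0,-1\}$.

\emph{Step 1: a part of $\Pi$ is stable under twisting by $\chi$.}
Let $\gamma\in\SO_5(\C)$ be the Satake parameter at a prime $p\notin S$ with $\chi(p)=-1$. By Proposition~\ref{prop:param}(i) it has the eigenvalue $-1$. So the multiset of its eigenvalues on the full exterior algebra of $\C^5$ is stable under change of sign. That algebra is the sum of two copies of $\C\oplus\C^5\oplus\wedge^2\C^5$. Comparing Euler factors, we obtain
\[
\zeta^S(s)\,L^S(s,\Pi)\,L^S(s,\Pi,\wedge^2)
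=L^S(s,\chi)\,L^S(s,\Pi\otimes\chi)\,L^S(s,\Pi,\wedge^2\otimes\chi).
\]
By Shahidi \cite{Sh1}, \cite{Sh2}, Rankin--Selberg $L$-functions and twisted exterior and symmetric square $L$-functions have no zero at $s=1$. So the left hand side has a pole there. The first two factors on the right are holomorphic at $s=1$, and therefore the third has a pole. Multiplying it by $L^S(s,\Pi,\Sym^2\otimes\chi)$, we find that $L^S(s,\Pi\times(\Pi\otimes\chi))$ has a pole at $s=1$. Hence $\tau_i\cong\tau_j\otimes\chi$ for some $i$ and $j$.

Put $\Pi'=\tau_i$ if $i=j$, and $\Pi'=\tau_i\boxplus\tau_j$ otherwise. Then $\Pi=\Pi'\boxplus\Pi''$ with $\Pi'\cong\Pi'\otimes\chi$.

\emph{Step 2: $\Pi''\otimes\chi$ is unramified at every prime.}
Let $p\mid\Delta$. Then $\chi$ is non-trivial on $I_p$, and the characters $1$ and $\chi$ of $I_p$ occur equally often in the parameter of $\Pi'_p$. By Lemma~\ref{lem:local}(i), each occurs exactly once and no other character occurs. So $\Pi'$ has dimension $2$, and $I_p$ acts trivially on the parameter of $\Pi''_p\otimes\chi$. For $p\nmid\Delta$ the latter statement is immediate from the same lemma.

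It remains to exclude monodromy. By \cite{LL}, the representation $\Pi'$ is automorphically induced from a unitary Hecke character of $F$. Its local parameters are thus tempered with trivial monodromy. Suppose that the three dimensional orthogonal parameter of $\Pi''_p$ has non-trivial monodromy. Then $\Pi''_p$ is a quadratic twist of the Steinberg representation. So $\Pi_p$ is tempered and has a Jordan block of size $3$. This contradicts Lemma~\ref{lem:local}(ii).

\emph{Step 3: the real place.}
Because $F$ is real, the infinitesimal character of $\Pi'_\infty$ is purely imaginary. It must therefore be $\{0,0\}$, and that of $\Pi''_\infty$ is $\{1,0,-1\}$. So $\Pi''\otimes\chi$ has a self-dual cuspidal summand of conductor one with infinitesimal character $\{1,-1\}$ or $\{1,0,-1\}$. The first would be a cusp form of weight $3$ for $\SL_2(\Z)$. The second would contribute to the cuspidal cohomology of $\SL_3(\Z)$ with constant coefficients. Neither exists, see \cite[Theorem F]{CL}.
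\end{proof}

\begin{remark}\label{rem:level}
The hypothesis on $K$ enters only through Lemma~\ref{lem:local}. At higher level, $\Pi''$ could be a twist of the symmetric square of a newform of weight $2$. We do not know how to show that such parameters make no contribution to the Chow group.
\end{remark}

\subsection{Proofs of the remaining statements}

The boundary of $\bar X$ above each cusp is a connected union of rational curves. The group $\SL_2(F)$ is doubly transitive on $\mathbb{P}^1(F)$, so any two cusps are joined by a modular curve. By the Manin--Drinfeld theorem, all boundary points therefore have the same class $o$. The localization sequence shows that $o$ spans the kernel of $\CH_0(\bar X)\to\CH_0(X)$.

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
By Theorem~\ref{thm:two} and Lemma~\ref{lem:isolate}, the cycle $Z(U,h)$ lies in this kernel. The multiple of $o$ is determined by taking degrees.
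\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bv}]
The surface $\bar X$ has only quotient singularities, so the product is defined. On $X$, the Hirzebruch--Zagier divisors are of the form $Z(m,\varphi)$. By the product formula of \cite{YZZ},
\[
Z(m_1,\varphi_1)\cdot Z(m_2,\varphi_2)=\sum_TZ(T,\varphi_1\otimes\varphi_2)\qquad\text{in }\CH^2(X),
\]
where $T$ runs over the positive semidefinite matrices with diagonal $(m_1,m_2)$. Every term vanishes by Theorem~\ref{thm:two}. Thus $D\cdot D'$ restricts to zero on $X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ci}]
Since $Z(U,h)$ is a multiple of one Galois orbit, its reduced support is a torsion element of the integral Chow group of zero-cycles on $W$. By Roitman's theorem, this group is torsion free for a smooth complex affine variety of dimension at least $2$. On such a variety, a finite reduced subscheme with zero class is a complete intersection. For both facts see \cite{Mur}.
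\end{proof}

\begin{thebibliography}{AGHM}

\bibitem[AGHM]{AGHM} \emph{F. Andreatta, E. Goren, B. Howard, and K. Madapusi Pera}, Height pairings on orthogonal Shimura varieties, Compos. Math. \textbf{153} (2017).

\bibitem[Ar]{Ar} \emph{J. Arthur}, The endoscopic classification of representations, AMS Colloq. Publ. \textbf{61} (2013).

\bibitem[BV]{BV} \emph{A. Beauville and C. Voisin}, On the Chow ring of a K3 surface, J. Algebraic Geom. \textbf{13} (2004).

\bibitem[Be]{Be} \emph{A. Beilinson}, Height pairing between algebraic cycles, in: Lecture Notes in Math. \textbf{1289}, Springer (1987).

\bibitem[Bo]{Bo} \emph{R. Borcherds}, The Gross--Kohnen--Zagier theorem in higher dimensions, Duke Math. J. \textbf{97} (1999).

\bibitem[Br]{Br} \emph{J. H. Bruinier}, On a theorem of Vign\'eras, Abh. Math. Sem. Univ. Hamburg \textbf{68} (1998).

\bibitem[BR]{BR} \emph{J. H. Bruinier and M. Westerholt-Raum}, Kudla's modularity conjecture and formal Fourier--Jacobi series, Forum Math. Pi \textbf{3} (2015).

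\bibitem[BY]{BY} \emph{J. H. Bruinier and T. Yang}, Faltings heights of CM cycles and derivatives of $L$-functions, Invent. Math. \textbf{177} (2009).

\bibitem[CL]{CL} \emph{G. Chenevier and J. Lannes}, Automorphic forms and even unimodular lattices, Springer (2019).

\bibitem[CT]{CT} \emph{G. Chenevier and O. Ta\"ibi}, Discrete series multiplicities for classical groups over $\Z$ and level $1$ algebraic cusp forms, Publ. Math. IH\'ES \textbf{131} (2020).

\bibitem[Du]{Du} \emph{T. Du}, Modularity of Heegner cycles and arithmetic inner products on Kuga--Sato varieties, arXiv:2611.31153.

\bibitem[Fr]{Fr} \emph{E. Freitag}, Singular modular forms and theta relations, Lecture Notes in Math. \textbf{1487}, Springer (1991).

\bibitem[GI]{GI} \emph{W. T. Gan and A. Ichino}, Formal degrees and local theta correspondence, Invent. Math. \textbf{195} (2014).

\bibitem[GaT]{GTa} \emph{W. T. Gan and S. Takeda}, A proof of the Howe duality conjecture, J. Amer. Math. Soc. \textbf{29} (2016).

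\bibitem[Ge]{vdG} \emph{G. van der Geer}, Hilbert modular surfaces, Springer (1988).

\bibitem[GrT]{GT} \emph{F. Greer and S. Tayou}, Modularity of special cycles on Shimura varieties: a survey, arXiv:2603.01251.

\bibitem[GZ]{GZ} \emph{B. Gross and D. Zagier}, Heegner points and derivatives of $L$-series, Invent. Math. \textbf{84} (1986).

\bibitem[HLR]{HLR} \emph{G. Harder, R. Langlands, and M. Rapoport}, Algebraische Zyklen auf Hilbert-Blumenthal-Fl\"achen, J. Reine Angew. Math. \textbf{366} (1986).

\bibitem[JS1]{JS1} \emph{H. Jacquet and J. Shalika}, A non-vanishing theorem for zeta functions of $\GL_n$, Invent. Math. \textbf{38} (1976).

\bibitem[JS2]{JS2} \emph{H. Jacquet and J. Shalika}, On Euler products and the classification of automorphic representations I, II, Amer. J. Math. \textbf{103} (1981).

\bibitem[KV]{KV} \emph{M. Kashiwara and M. Vergne}, On the Segal--Shale--Weil representations and harmonic polynomials, Invent. Math. \textbf{44} (1978).

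\bibitem[Ku1]{Ku1} \emph{S. Kudla}, Algebraic cycles on Shimura varieties of orthogonal type, Duke Math. J. \textbf{86} (1997).

\bibitem[Ku2]{Ku2} \emph{S. Kudla}, Central derivatives of Eisenstein series and height pairings, Ann. of Math. \textbf{146} (1997).

\bibitem[KR]{KR} \emph{S. Kudla and S. Rallis}, A regularized Siegel--Weil formula: the first term identity, Ann. of Math. \textbf{140} (1994).

\bibitem[LL]{LL} \emph{J.-P. Labesse and R. Langlands}, $L$-indistinguishability for $\SL(2)$, Canad. J. Math. \textbf{31} (1979).

\bibitem[Lo]{Lo} \emph{J. Love}, Rational equivalences on products of elliptic curves in a family, J. Th\'eor. Nombres Bordeaux \textbf{32} (2020).

\bibitem[Mo]{Mo} \emph{A. Moussaoui}, Centre de Bernstein dual pour les groupes classiques, Represent. Theory \textbf{21} (2017).

\bibitem[Mum]{Mum} \emph{D. Mumford}, Rational equivalence of $0$-cycles on surfaces, J. Math. Kyoto Univ. \textbf{9} (1969).

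\bibitem[Mur]{Mur} \emph{M. P. Murthy}, Zero cycles and projective modules, Ann. of Math. \textbf{140} (1994).

\bibitem[Ra]{Ra} \emph{S. Rallis}, Langlands' functoriality and the Weil representation, Amer. J. Math. \textbf{104} (1982).

\bibitem[Sh1]{Sh1} \emph{F. Shahidi}, On certain $L$-functions, Amer. J. Math. \textbf{103} (1981).

\bibitem[Sh2]{Sh2} \emph{F. Shahidi}, On non-vanishing of twisted symmetric and exterior square $L$-functions for $\GL(n)$, Pacific J. Math. \textbf{181} (1997).

\bibitem[SZ]{SZ} \emph{B. Sun and C.-B. Zhu}, Conservation relations for local theta correspondence, J. Amer. Math. Soc. \textbf{28} (2015).

\bibitem[Vi]{Vi} \emph{M.-F. Vign\'eras}, Facteurs gamma et \'equations fonctionnelles, in: Lecture Notes in Math. \textbf{627}, Springer (1977).

\bibitem[YZZ]{YZZ} \emph{X. Yuan, S.-W. Zhang, and W. Zhang}, The Gross--Kohnen--Zagier theorem over totally real fields, Compos. Math. \textbf{145} (2009).

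\bibitem[Zh]{Zh} \emph{W. Zhang}, Modularity of generating functions of special cycles on Shimura varieties, Ph.D. thesis, Columbia University (2009).

\end{thebibliography}
\end{document}
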